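\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BD}{\mathbb{D}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BG}{\mathbb{G}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\FC}{\mathfrak{C}}
\newcommand{\ch}{\mathsf{ch}}
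\newcommand{\td}{\mathsf{td}}
\newcommand{\rr}{\mathsf{rr}}
\newcommand{\vir}{\mathsf{vir}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ktop}{K_{\mathrm{top}}}

\title{Stable pairs and deformations of rational threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We attach to a rationally connected threefold a group of Pandharipande--Thomas invariants which records the descendents of its odd cohomology together with an integral structure. The integral structure comes from $K$-theory. We prove that these invariants can be transported along birational morphisms, and that they are represented by algebraic families of curves on every deformation of the threefold.

As an application we show that for every smooth projective deformation $X$ of a rational threefold:
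\begin{enumerate}
\item[(i)] the minimal class of the intermediate Jacobian of $X$ is algebraic,
\item[(ii)] $X$ has a universal cycle of codimension $2$, and
\item[(iii)] $X$ has an integral cohomological decomposition of the diagonal.
\end{enumerate}
Hence a single fiber without such a decomposition forces \emph{every} fiber of a smooth family of threefolds to be irrational.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}
Is a smooth projective deformation of a rational variety again rational? The answer is yes for curves and surfaces. It is no in dimension $4$, by the examples of Hassett, Pirutka and Tschinkel \cite{HPT}. In dimension $3$ the question is open. The rational fibers of a family are known to form a countable union of closed subsets of the base \cite{dFF,KT}, and \emph{stable} rationality is known not to be deformation invariant \cite{HKT}.

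The examples of \cite{HPT,HKT} rest on the degeneration method of Voisin \cite{V2} and Colliot-Th\'el\`ene--Pirutka \cite{CTP}. That method obstructs a decomposition of the diagonal on the very general fiber of a family. It gives no information about a prescribed smooth fiber. In this paper we prove that for threefolds the cohomological form of the obstruction rules out rationality of all smooth fibers.

The proof uses curve counting. The odd cohomology of a threefold is the difficult part of its enumerative geometry; for Fano complete intersections it was brought into the GW/PT correspondence by Oberdieck \cite{Ob}. It is also the part which carries the classical obstructions to rationality \cite{CG}. We show that stable pairs with odd insertions see enough of these obstructions, over the integers, to carry them across a family.

\subsection{Rational threefolds}
Let $X$ be a rationally connected smooth projective threefold. Its intermediate Jacobian $(J,\theta)$ is a principally polarized abelian variety with
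\[ H_1(J,\BZ) = H^3(X,\BZ)/\text{torsion}. \]
A \emph{universal cycle} is a class in $\mathrm{CH}^2(J \times X)$ which is homologically trivial on the fibers over $J$ and whose Abel--Jacobi map $J \to J$ is the identity. A \emph{cohomological decomposition of the diagonal} is an equality
\[ [\Delta_X] = [X \times x] + [Z] \quad \text{in } H^6(X \times X,\BZ), \]
where $x$ is a point and $Z$ is a cycle supported on $D \times X$ for a divisor $D \subset X$.

Our main result is the following.

\begin{thm} \label{thm:main}
Let $X$ be a smooth projective threefold which is deformation equivalent to a rational threefold. Then:
\begin{enumerate}
\item[(i)] For all $k$ the class $\theta^k/k! \in H^{2k}(J,\BZ)$ is the class of an algebraic cycle with integer coefficients. In particular this holds for the minimal class, where $k = \dim J - 1$.
\item[(ii)] $X$ has a universal cycle.
\item[(iii)] $X$ has a cohomological decomposition of the diagonal.
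\end{enumerate}
\end{thm}

If $X$ itself is rational, then $J$ is a product of Jacobians of curves and the theorem is classical. These curves are centers of blow-ups which resolve a birational map $\p^3 \dashrightarrow X$. The difficulty is that neither the resolution nor its centers need to deform with $X$.

\begin{cor} \label{cor:all}
Let $\CX \to B$ be a smooth projective family of threefolds over a connected base. If one fiber has no cohomological decomposition of the diagonal, then no fiber is rational.
\end{cor}

\begin{cor} \label{cor:nodal}
Let $\CX \to B$ be a flat projective family of threefolds over a smooth connected curve. Assume that one fiber has only ordinary double points, and that its resolution is rationally connected and has non-zero torsion in $H^3(-,\BZ)$. Then no smooth fiber is rational.
\end{cor}

In the situation of Corollary~\ref{cor:nodal}, Voisin \cite{V2} proved that the very general fiber is not stably rational. She applied this to the desingularized quartic double solids with at most seven nodes, and showed that the very general one has no cohomological decomposition of the diagonal. By Corollary~\ref{cor:all} every smooth projective deformation of these threefolds is irrational. With seven nodes the intermediate Jacobian has dimension $3$, so the criterion of Clemens and Griffiths gives nothing. In the same way, any proof that the minimal class is not algebraic on a very general intermediate Jacobian, such as that of Engel, de Gaay Fortman and Schreieder \cite{EGS}, now yields irrationality of every smooth member of the family.

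\begin{rmk}
We do not prove that rationality is deformation invariant in dimension $3$. Nor do we show that $J$ is a product of Jacobians, or that the decomposition in (iii) lifts to the Chow group.
\end{rmk}

\subsection{Pandharipande--Thomas theory}
Fix a rationally connected smooth projective threefold $X_0$ and put
\[ V = H^3(X_0,\BQ). \]
Let $\BD$ be the algebra of formal descendents $\tau_k(v)$ of classes $v \in V$. For every smooth projective threefold $Y$ with a morphism to $X_0$ we define in Section~\ref{sec:invariants} a subgroup
\[ \Lambda(Y) \subset \Hom(\BD,\BQ). \]
It is generated by integrals over the moduli spaces of stable pairs \cite{PT} on $Y$. The classes of $V$ are inserted cohomologically. All other insertions, and the virtual class, are taken in integral $K$-theory.

\begin{thm} \label{thm:birational}
If $Y \to X_0$ is a birational morphism, then $\Lambda(Y) = \Lambda(X_0)$.
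\end{thm}

It is essential that this is an equality of abelian groups. All three statements of Theorem~\ref{thm:main} hold with $\BQ$-coefficients for every rationally connected threefold.

Theorem~\ref{thm:main} is deduced as follows. If $X_0$ is rational, we take for $Y$ an iterated blow-up of $\p^3$. The exceptional lines give elements of $\Lambda(Y)$ which represent the centers. By Theorem~\ref{thm:birational} these elements are integral combinations of invariants of $X_0$. Hence they are represented by algebraic families of curves on every deformation $X$. A Fourier transform then produces the required cycles on $J$ and $J \times X$.

\subsection{Related work}
The degeneration formula we use is due to Li and Wu \cite{LW}, see also \cite{MPT} and \cite[Sec.~3]{Ob}. Its $K$-theoretic form was developed by Okounkov \cite{Ok} and Qu \cite{Qu}. Recovering relative from absolute invariants by a triangular system goes back to Maulik and Pandharipande \cite{MP}. It was applied to birational geometry by Hu, Li and Ruan \cite{HLR}, and it is used for stable pairs in \cite[Sec.~6]{Ob}. In these works the system is inverted over $\BQ$. We invert it over $\BZ$ by writing the diagonal of the Hilbert scheme of points as a Chern class, following Ellingsrud--Str\o mme \cite{ES} and Carlsson--Okounkov \cite{CO}.

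The passage from a curve to the classes $\theta^k/k!$ is modeled on Mattuck's computation of the Chern classes of Picard bundles \cite{Mat}; see \cite{BG} for integral Fourier transforms and the minimal class. Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY} have obtained obstructions to rationality from quantum cohomology. Their invariants are defined with coefficients in a field of characteristic zero, and we do not use them. The GW/PT correspondence is not used either.

\subsection{Contents}
Section~\ref{sec:invariants} defines the groups $\Lambda$, both in the absolute and in the relative case. In Section~\ref{sec:degeneration} we study them under degeneration and prove Theorem~\ref{thm:birational}. Section~\ref{sec:lines} computes the contribution of the exceptional lines of an iterated blow-up. In Section~\ref{sec:cycles} we construct cycles on the deformations and prove Theorem~\ref{thm:main} and its corollaries.

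\subsection{Conventions}
We work over $\BC$. Two varieties are deformation equivalent if they are joined by a chain of smooth projective families over connected bases. Curve classes are taken modulo torsion.

We write $G(M)$ for the Grothendieck group of coherent sheaves, and $K(M)$ for that of perfect complexes. The latter is a $\lambda$-ring under derived exterior powers. We write $\Ktop(M)$ for topological $K^0$. All these groups have integer coefficients. Pullbacks along projections are often omitted.

\section{Integral stable pair invariants} \label{sec:invariants}

\subsection{Riemann--Roch}
Let $M$ be a proper Deligne--Mumford stack with coarse space $q : M \to |M|$. For $\CG \in G(M)$ let
\[ \rr(\CG) \in H_{\ast}(|M|,\BQ) = H_{\ast}(M,\BQ) \]
be the Baum--Fulton--MacPherson Riemann--Roch class of $q_{\ast}\CG$; see \cite[Ch.~18]{Fulton}, and \cite{Gillet} for algebraic spaces. Since $q_{\ast}$ is exact and satisfies the projection formula, the usual properties carry over:
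\begin{enumerate}
\item[(R1)] $\rr$ commutes with proper pushforward.
\item[(R2)] If $a$ is pulled back from the $K$-theory of a projective scheme, then $\rr(\CG \otimes a) = \ch(a) \cap \rr(\CG)$.
\item[(R3)] If $T$ is smooth and projective, then $\rr(\CG \boxtimes \CO_T) = \rr(\CG) \times (\td(T) \cap [T])$.
\item[(R4)] If $\mathcal{M} \to \BA^1$ is proper and $\CG \in G(\mathcal{M})$, then the image of $\rr(b^{!}\CG)$ in $H_{\ast}(\mathcal{M},\BQ)$ does not depend on $b \in \BA^1$. Here $b^{!}$ is the Gysin restriction to the fiber.
\end{enumerate}

\subsection{Descendents}
Let $Y$ be a smooth projective threefold with a morphism to $X_0$. We view classes $v \in V$ as classes on $Y$ by pullback. Let $S \subset Y$ be a smooth connected divisor, or the empty set. We write
\[ P = P_{n,\beta}(Y,S) \]
for the moduli stack of stable pairs relative to $S$, with curve class $\beta$ and Euler characteristic $n$ \cite{LW}. It is a proper Deligne--Mumford stack, and a projective scheme if $S$ is empty. For $\beta$ of bounded degree it is empty when $n \ll 0$. It has a virtual structure sheaf $\CO^{\vir} \in G(P)$, and an evaluation map to the Hilbert scheme of points,
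\[ \ev : P \to S^{[d]}, \qquad d = S \cdot \beta. \]
If $S$ is empty, then $S^{[d]}$ is a point.

Let $\pi$ be the projection from the universal expansion of $Y$ to $P$, and let $\BF$ be the universal sheaf. The descendents of $v \in V$ are
\[ \tau_k(v) = \pi_{\ast}\big( \ch_{2+k}(\BF) \cdot v \big) \in H^{2k+1}(P,\BQ), \qquad k \geq 0. \]
Let $\BD$ be the free graded commutative $\BQ$-algebra on symbols $\tau_k(v)$, linear in $v$ and of degree $2k+1$. Each $D \in \BD$ defines a cohomology class on $P$.

\subsection{Insertions}
The remaining insertions may depend on an auxiliary smooth projective variety $T$.

\begin{defn}
A class $\xi \in K(Y \times T)$ is \emph{admissible} if
\[ \pr_{T\ast}\big( \ch(\xi) \cdot v \big) = 0 \quad \text{for all } v \in V. \]
\end{defn}

For example, if $V$ restricts to zero on $S$, then every class pushed forward from $S \times T$ is admissible.

Since $\BF$ is flat over $P$, every $\xi \in K(Y \times T)$ defines a class
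\[ [\xi] = R\pi_{\ast}(\BF \otimes \xi) \in K(P \times T). \]
An \emph{insertion} is a polynomial $\sigma$, with coefficients in $K(T)$, in the exterior powers $\lambda^j[\xi]$ of finitely many such classes with $\xi$ admissible.

\subsection{The invariants}
\begin{defn}
For an insertion $\sigma$ and a class $t \in \Ktop(S^{[d]} \times T)$, define a linear function on $\BD$ by
\[
\langle \sigma, t \rangle^{(Y,S)}_{n,\beta}(D) = \int_{\rr\left( (\CO^{\vir} \boxtimes \CO_T) \otimes \sigma \right)} D \cdot \ev^{\ast}\ch(t).
\]
Let $\Lambda(Y,S) \subset \Hom(\BD,\BQ)$ be the subgroup generated by these functions for all $n,\beta,T,\sigma,t$. If $S$ is empty we write $\Lambda(Y)$.
\end{defn}

\begin{example}
Assume that $S$ is empty. Then $P$ is a scheme, and the virtual Riemann--Roch theorem \cite{FG} gives
\begin{equation} \label{eq:absolute}
\langle \sigma, t \rangle^{Y}_{n,\beta}(D) = \int_{[P]^{\vir} \times [T]} \td(T_P^{\vir})\, \td(T)\, \ch(\sigma)\, \ch(t)\, D.
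\end{equation}
\end{example}

\begin{rmk}
Relative stable pairs have automorphisms, so relative virtual cycles have denominators. In contrast, the pushforward of a coherent sheaf from a proper Deligne--Mumford stack is an integral class. This is the reason for working in $K$-theory.
\end{rmk}

\section{Degeneration} \label{sec:degeneration}
In this section $W \to \BA^1$ is a simple degeneration. That is, $W$ is smooth and projective over $\BA^1$, and the fiber over $0$ is the transversal union
\[ W_0 = Y_1 \cup_S Y_2 \]
of two smooth threefolds along a smooth connected surface. We assume that
\begin{enumerate}
\item[(a)] the restriction of $W$ to $\BG_m$ is a product $Y \times \BG_m$,
\item[(b)] the given morphism $Y \to X_0$ extends to $W \to X_0$, and
\item[(c)] $V$ restricts to zero on $Y_2$.
\end{enumerate}
By (a), line bundles on $Y$ extend to $W$. Hence a curve class on $Y$ is determined by its image in $W$.

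\subsection{The special fiber}
We first recall a fact about the bubbles. Let $p : \p_S \to S$ be a $\p^1$-bundle with a section $S$, and let $(F,s)$ be a stable pair whose class is $d$ times the fiber. We have $R^1p_{\ast}F(-S) = 0$. Hence
\begin{equation} \label{eq:minimal}
\chi(F) \geq d,
\end{equation}
with equality if and only if the pair is pulled back from a subscheme of $S$ of length $d$.

Fix $(n,\beta)$ and let $\CP \to \BA^1$ be the moduli stack of stable pairs on the expanded fibers of $W$. Its special fiber is the union of closed substacks
\[ \iota_{\delta} : P_1 \times_{S^{[d]}} P_2 \to \CP, \qquad P_i = P_{n_i,\beta_i}(Y_i,S). \]
They are indexed by finitely many splittings $\delta = (n_1,\beta_1,n_2,\beta_2)$, where
\[ \beta_1 + \beta_2 = \beta, \qquad d = S \cdot \beta_1 = S \cdot \beta_2, \qquad n_1 + n_2 - d = n. \]
Let $\Delta$ be the diagonal of $S^{[d]}$. The following is a form of the $K$-theoretic degeneration formula of \cite{Ok,Qu} in which the gluing correction is placed on one side.

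\begin{lemma} \label{lemma:sheaf}
In the $G$-theory of the special fiber,
\[ 0^{!}\CO^{\vir}_{\CP} = \sum_{\delta} \iota_{\delta\ast}\, \Delta^{!}\Big( \CO^{\vir}_{P_1} \boxtimes \big( \CO^{\vir}_{P_2} \otimes L_{\delta} \big) \Big) \]
for line bundles $L_{\delta}$ on $P_2$. The bundle $L_{\delta}$ is trivial if no pair in $P_2$ has an expanded target.
\end{lemma}

\begin{proof}
We use the following results of \cite{LW}. The stack $\CP$ has a perfect obstruction theory relative to the smooth stack $\FC$ of weighted expansions. The fiber $\FC_0$ is a reduced normal crossing divisor with smooth components $\FC_{\delta}$, each of which is the product of the stacks of weighted expansions of $(Y_1,S)$ and $(Y_2,S)$. The preimage of $\FC_{\delta}$ is $P_1 \times_{S^{[d]}} P_2$, and its obstruction theory is compatible over $\Delta$ with that of $P_1 \times P_2$. By functoriality of virtual pullback in $K$-theory \cite{Qu}, the virtual pullback of $\CO_{\FC_0}$ is $0^{!}\CO^{\vir}_{\CP}$ and that of $\CO_{\FC_{\delta}}$ is $\Delta^{!}(\CO^{\vir}_{P_1} \boxtimes \CO^{\vir}_{P_2})$. We may discard from $\FC$ the strata which do not meet the image of $\CP$.

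Let $\omega$ be ample on $Y_1$. Choose a total order on the splittings which refines the lexicographic order on $(\omega \cdot \beta_1, n_1)$. Each singular divisor of the target of a stable pair defines a splitting. Moving this divisor across one bubble towards $Y_2$ strictly increases the splitting: either $\omega \cdot \beta_1$ grows, or the bubble carries a fiber class and $n_1$ grows by \eqref{eq:minimal} and stability.

The sheaf $\CO_{\FC_0}$ has a filtration with quotients
\[ \CO_{\FC_{\delta}}\Big( - \sum_{\delta' > \delta} \FC_{\delta'} \Big). \]
For $\delta' > \delta$, the divisor $\FC_{\delta'}$ meets $\FC_{\delta}$ only where $Y_2$ is expanded, and the intersection is pulled back from the second factor. Virtual pullback of the filtration gives the claim.
\end{proof}

\subsection{Degeneration formula}
\begin{prop} \label{prop:degeneration}
We have $\Lambda(Y) \subset \Lambda(Y_1,S)$.
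\end{prop}

\begin{proof}
Consider a generator $\langle \sigma,t \rangle^Y_{n,\beta}$. Since $W$ is smooth, each class $\xi$ occurring in $\sigma$ extends from $Y \times \BG_m \times T$ to a class $\widetilde{\xi} \in K(W \times T)$. Choose such extensions. They define an extension $\widetilde{\sigma} \in K(\CP \times T)$ of $\sigma$.

Let $\xi_i$ be the restriction of $\widetilde{\xi}$ to $Y_i \times T$. We have $[Y] = [Y_1] + [Y_2]$ in $H_6(W)$, and $V$ vanishes on $Y_2$. Hence $\xi_1$ is admissible.

Over $P_1 \times_{S^{[d]}} P_2$ there is an exact sequence
\[ 0 \to \BF \to \BF_1 \oplus \BF_2 \to \CO_{\CZ} \to 0, \]
where $\CZ \subset S^{[d]} \times S$ is the universal subscheme. Therefore
\begin{equation} \label{eq:split}
\iota_{\delta}^{\ast}[\widetilde{\xi}] = [\xi_1] + \Big( [\xi_2] - R\pi_{\ast}(\CO_{\CZ} \otimes \xi_2|_S) \Big).
\end{equation}
The term in brackets is pulled back from $P_2 \times T$. By the addition formula for exterior powers,
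\[ \iota_{\delta}^{\ast}\widetilde{\sigma} = \sum_l \sigma_l \otimes \sigma_l', \]
where the $\sigma_l$ are insertions for $(Y_1,S)$ and $\sigma_l' \in K(P_2 \times T)$.

The descendent $\tau_k(v)$ extends to $\CP$ and restricts to the sum of the descendents on $P_1$ and $P_2$. The second summand is zero by (c). So every $D \in \BD$ restricts to a class pulled back from $P_1$.

Now apply (R4) and Lemma~\ref{lemma:sheaf}, and push each term forward to $P_1 \times T$ using (R1). The factor $P_2$ contributes the integral class
\[ \eta_{\delta,l} = \ev_{\ast}\big( \CO^{\vir}_{P_2} \otimes L_{\delta} \otimes \sigma_l' \big) \in G(S^{[d]} \times T) = K(S^{[d]} \times T). \]
By (R2) we obtain
\begin{equation} \label{eq:degeneration}
\langle \sigma, t \rangle^Y_{n,\beta} = \sum_{\delta} \sum_l \langle \sigma_l,\ \eta_{\delta,l} \cdot t \rangle^{(Y_1,S)}_{n_1,\beta_1}. \qedhere
\end{equation}
\end{proof}

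\subsection{Invertibility}
Let $S$ be a smooth projective surface and let $H$ and $H'$ be two copies of $S^{[d]}$, with universal ideal sheaves $\CI$ and $\CI'$. Consider the class of rank $2d$
\[ \mathsf{E} = \chi(\CO_S) - R\pi_{\ast} R\mathcal{H}om(\CI',\CI) \in K(H \times H'). \]
By Carlsson and Okounkov \cite[Thm.~1]{CO} we have
\begin{equation} \label{eq:CO}
c_{2d}(\mathsf{E}) = [\Delta] \quad \text{in } H^{\ast}(H \times H',\BQ).
\end{equation}
Indeed, their vertex operator is a product of an exponential of creation operators and an exponential of annihilation operators. For the trivial line bundle one factor is the identity, so the part preserving the number of points is the identity.

Let $\kappa = \gamma^{2d}(\mathsf{E} - 2d)$, where $\gamma^{j}$ is Grothendieck's $\gamma$-operation. It is an integral linear combination of exterior powers of $\mathsf{E}$.

\begin{lemma} \label{lemma:invertible}
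For every $t \in \Ktop(H \times T)$ there is a class $t' \in \Ktop(H' \times T)$ such that $\pr_{H \times T\,!}(\kappa \cdot t')$ has the same Chern character as $t$.
\end{lemma}

\begin{proof}
The class $\ch(\kappa)$ is $c_{2d}(\mathsf{E})$ plus terms of higher degree. By \eqref{eq:CO} and Riemann--Roch, the map $t' \mapsto \pr_{!}(\kappa \cdot t')$ acts on Chern characters as the identity plus an operator which raises the degree. It is therefore a unipotent endomorphism of the lattice $\ch(\Ktop(H \times T))$, and so is bijective.
\end{proof}

\begin{prop} \label{prop:relative}
Let $S \subset Y$ be a smooth connected divisor on which $V$ restricts to zero. Then $\Lambda(Y,S) \subset \Lambda(Y)$.
\end{prop}

\begin{proof}
We show that $\langle \sigma,t \rangle^{(Y,S)}_{n,\beta}$ lies in $\Lambda(Y)$ for all $T,\sigma,t$, by lexicographic induction on $(\omega \cdot \beta, n)$. The induction is well-founded because $n$ is bounded below in each degree.

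\vspace{4pt}
\noindent\textbf{Step 1: An absolute invariant.}
Let $d = S \cdot \beta$ and let $j : S \to Y$ be the inclusion. We use $H' \times T$ as the auxiliary variety. The class
\[ \xi_0 = j_{\ast}(\CI'^{\vee}) \in K(Y \times H') \]
is admissible, where $\vee$ is the derived dual. Put
\[ \mathsf{E}_Y = [\xi_0] + \chi(\CO_S) - R\pi_{\ast}(\CI'^{\vee}), \qquad \kappa_Y = \gamma^{2d}(\mathsf{E}_Y - 2d). \]
Then $\sigma \cdot \kappa_Y$ is an insertion. With $t'$ as in Lemma~\ref{lemma:invertible}, consider
\begin{equation} \label{eq:test}
\langle \sigma \cdot \kappa_Y,\ t' \rangle^Y_{n,\beta} \in \Lambda(Y).
\end{equation}

\vspace{4pt}
\noindent\textbf{Step 2: Degeneration.}
Let $W = \Bl_{S \times 0}(Y \times \BA^1)$. Its special fiber is $Y \cup_S \p_S$, where $\p_S$ is a $\p^1$-bundle over $S$, so conditions (a)--(c) hold. We extend the classes occurring in $\sigma$ by pullback along $W \to Y$. We extend $\xi_0$ by pushforward from the proper transform of $S \times \BA^1$, which meets $W_0$ in the section of $\p_S$ disjoint from $Y$.

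Apply \eqref{eq:degeneration} to \eqref{eq:test}. If $\beta_2$ is not a fiber class, then $\omega \cdot \beta_1 < \omega \cdot \beta$. If it is, then $\beta_1 = \beta$, and $n_1 \leq n$ by \eqref{eq:minimal}. By induction, all terms lie in $\Lambda(Y)$ except possibly that of the splitting with $(n_1,\beta_1) = (n,\beta)$. Hence this term lies in $\Lambda(Y)$ too.

\vspace{4pt}
\noindent\textbf{Step 3: The leading term.}
For this splitting $n_2 = d$, so $P_2 = H$ parametrizes the pairs pulled back from $S$. It is smooth of the expected dimension $2d$, and no target is expanded. Thus $\CO^{\vir}_{P_2} \otimes L_{\delta} = \CO_H$.

For a class pulled back from $Y$, the bracket in \eqref{eq:split} vanishes. So the extension of $\sigma$ restricts to $\sigma$. The extension of $[\xi_0]$ restricts to $R\pi_{\ast}(\CO_{\CZ} \otimes \CI'^{\vee})$. So $\mathsf{E}_Y$ restricts to $\mathsf{E}$, and $\kappa_Y$ restricts to $\kappa$. The leading term is therefore
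\[ \langle \sigma,\ \kappa \cdot t' \rangle^{(Y,S)}_{n,\beta} = \langle \sigma, t \rangle^{(Y,S)}_{n,\beta}, \]
where we integrated over $H'$ using (R3) and Lemma~\ref{lemma:invertible}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:birational}}
Let $Y \to X_0$ be birational, and let $\widetilde{Y} \to Y$ be the blow-up of a point or a smooth connected curve $Z$. We first show that $\Lambda(\widetilde{Y}) = \Lambda(Y)$.

The family $\Bl_{Z \times 0}(Y \times \BA^1)$ is a degeneration
\[ Y \rightsquigarrow \widetilde{Y} \cup_E \p(N_{Z/Y} \oplus \CO), \]
where $E$ is the exceptional divisor. The second component maps to $X_0$ through $Z$, so $V$ vanishes on it. Propositions~\ref{prop:degeneration} and~\ref{prop:relative} give
\[ \Lambda(Y) \subset \Lambda(\widetilde{Y},E) \subset \Lambda(\widetilde{Y}). \]

For the converse, choose a smooth very ample surface $S \subset Y$ containing $Z$. It exists because $2 \dim Z < \dim Y$. Since $H^1(Y,\BQ) = 0$, the Lefschetz theorem and Poincar\'e duality give $H^3(S,\BQ) = 0$. In $\Bl_{S \times 0}(Y \times \BA^1)$ blow up the proper transform of $Z \times \BA^1$. The result is a degeneration
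\[ \widetilde{Y} \rightsquigarrow Y \cup_S \Bl_Z \p_S. \]
The second component maps to $X_0$ through $S$, so $V$ vanishes on it. Hence
\[ \Lambda(\widetilde{Y}) \subset \Lambda(Y,S) \subset \Lambda(Y). \]

By weak factorization \cite[Thm.~0.1.1]{AKMW}, $Y$ and $X_0$ are joined by blow-ups and blow-downs along smooth centers, in such a way that each intermediate threefold has a projective morphism to $Y$ or to $X_0$. All of them thus map to $X_0$, compatibly, and the theorem follows. \qed

\section{Exceptional lines} \label{sec:lines}
Consider a sequence of blow-ups of points and smooth connected curves,
\[ Y = Y_m \to Y_{m-1} \to \cdots \to Y_0 = \p^3, \]
with centers $C_i \subset Y_{i-1}$. There is a decomposition
\begin{equation} \label{eq:decomposition}
H^3(Y,\BZ) = \bigoplus_i H_i, \qquad H_i \cong H^1(C_i,\BZ),
\end{equation}
which is orthogonal for the intersection form $(-,-)$. Let $e_i$ be the projector onto $H_i$.

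Assume that $C_i$ is a curve. Let $\ell_i$ be the pullback to $Y$ of the class of a fiber of the exceptional divisor $E_i \to C_i$ in $Y_i$. Since $c_1(Y) \cdot \ell_i = 1$, the moduli space $P_{1,\ell_i}(Y)$ has virtual dimension $1$. Define an integral alternating form on $H^3(Y,\BZ)$ by
\[ A_i(v,v') = \int_{[P_{1,\ell_i}(Y)]^{\vir}} \tau_0(v)\, \tau_0(v'). \]
The later blow-ups can make this moduli space large and singular. We only need the following part of $A_i$.

\begin{prop} \label{prop:lines}
For all $v,v' \in \bigoplus_{j \leq i} H_j$ we have $A_i(v,v') = -(e_i v, v')$.
\end{prop}

\begin{proof}
\textbf{Step 1: Reduction to a multiplicity.}
The support cycle of a pair in $P_{1,\ell_i}(Y)$ pushes forward in $Y_i$ to a single fiber of $E_i \to C_i$. Hence every smooth curve mapping to $P_{1,\ell_i}(Y)$ maps to $C_i$. For $\gamma \in H^{\ast}(Y_i)$, the class $\tau_0(\gamma)$ on such a curve is the pullback of the fiber integral of $\gamma|_{E_i}$.

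The virtual class is a $1$-cycle; let $\mu$ be its degree over $C_i$. The normal bundle of $E_i$ has degree $-1$ on the fibers, so for $v,v' \in H^3(Y_i,\BZ)$ we get
\[ A_i(v,v') = -\mu\,(e_i v,v'), \qquad \int_{[P_{1,\ell_i}(Y)]^{\vir}} \tau_0(\ell_i) = -\mu. \]
It remains to show that $\mu = 1$.

\vspace{4pt}
\noindent\textbf{Step 2: Degeneration.}
Let $S \subset Y_{i-1}$ be a general very ample surface. By Bertini, its preimage in each $Y_j$ with $j \geq i-1$ is smooth and transversal to the next center. So its preimage $\widetilde{S} \subset Y$ is an iterated blow-up of $S$ at points. Let $f_1,\ldots,f_N \in H_2(\widetilde{S})$ be the total transforms of the exceptional curves, where $f_1$ comes from a point of $S \cap C_i$. The image of $f_1$ in $Y$ is $\ell_i$.

Degenerate $Y$ to $Y \cup_{\widetilde{S}} \p_{\widetilde{S}}$, and note that $\p_{\widetilde{S}} = \p_S \times_S \widetilde{S}$. We extend the class $\ell_i$ so that it specializes to the class $f_1$ on the section at infinity. In any splitting, $\beta_1$ and $\beta_2$ are effective and are contracted in $Y_{i-1}$. Hence $d = \widetilde{S} \cdot \beta_1 = 0$, and $\beta_2$ is contracted by $\p_{\widetilde{S}} \to \p_S$. The cohomological degeneration formula \cite{LW} reads
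\[
-\mu = \sum_{\delta} \deg\, [P_{n_1,\beta_1}(Y,\widetilde{S})]^{\vir} \cdot \int_{[P_{n_2,\beta_2}(\p_{\widetilde{S}},\widetilde{S})]^{\vir}} \tau_0(f_1).
\]

\vspace{4pt}
\noindent\textbf{Step 3: The bubble.}
To compute the second factor we may deform $\widetilde{S}$ to a blow-up of $S$ at $N$ distinct points. Then $\beta_2$ is a non-negative combination of the $f_j$. The virtual dimension must be $1$, so $\beta_2 = f_j$ for some $j$. The insertion vanishes unless $j = 1$. This forces $\beta_1 = 0$, hence $n_1 = 0$ and $n_2 = 1$, and the first factor is $1$. The second moduli space is the $\p^1$ of lines in the exceptional divisor $f_1 \times \p^1$. The integral over it is $(f_1 \times \p^1) \cdot f_1 = -1$. Thus $\mu = 1$.
\end{proof}

\section{Cycles on the deformations} \label{sec:cycles}
From now on $X_0$ is rational and $X$ is deformation equivalent to $X_0$. We identify their cohomology and their topological $K$-theory by parallel transport. The threefold $X$ is rationally connected \cite{KMM}. Its integral cohomology is torsion free, since $H^{\ast}(X_0,\BZ)$ embeds in the cohomology of an iterated blow-up of $\p^3$.

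\subsection{Algebraic representatives}
The definition of $\Lambda$ involves arbitrary topological classes on the auxiliary varieties. On $X_0$ itself these can be removed.

\begin{prop} \label{prop:algebraic}
Let $\phi \in \Lambda(X_0)$. There are integers $m_j$ and smooth projective varieties $M_j$, each carrying a family of stable pairs on $X$, such that
\[ \phi(D) = \sum_j m_j \int_{M_j} \td(M_j) \cdot D \quad \text{for all } D \in \BD. \]
\end{prop}

\begin{proof}
We may assume that $\phi = \langle \sigma,t \rangle^{X_0}_{n,\beta}$.

The even integral cohomology of a rationally connected threefold is algebraic. In degree $2$ this is the Lefschetz $(1,1)$ theorem, and in degree $4$ it is a theorem of Voisin \cite{V1}. By the Atiyah--Hirzebruch spectral sequence, $K \to \Ktop$ is then surjective for both $X_0$ and $X$. Choose $\zeta_1,\ldots,\zeta_r \in K(X_0)$ which map to a basis of $\Ktop(X_0)$.

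Let $\xi \in K(X_0 \times T)$ be admissible. Then $\ch(\xi)$ has no K\"unneth component in $H^3(X_0) \otimes H^{\ast}(T)$, and $X_0$ has no other odd cohomology. The topological $K$-groups of $X_0$ are free, so the K\"unneth theorem gives classes $a_1,\ldots,a_r \in \Ktop(T)$ with
\[ \ch(\xi) = \ch\Big( \sum_k \zeta_k \boxtimes a_k \Big). \]
By Grothendieck--Riemann--Roch, $[\xi]$ and $\sum_k [\zeta_k] \boxtimes a_k$ have the same Chern character. So do their exterior powers. The formulas for exterior powers of sums and products have integer coefficients, hence
\[ \ch(\sigma) = \sum_l \ch(\sigma_l)\, \ch(b_l), \]
where $b_l \in \Ktop(T)$ and the $\sigma_l$ are integral polynomials in the $\lambda^j[\zeta_k]$. The numbers $\int_T \td(T)\, \ch(b_l t)$ are integers by the Atiyah--Hirzebruch integrality theorem. Formula \eqref{eq:absolute} becomes
\[ \phi(D) = \int_{[P_{n,\beta}(X_0)]^{\vir}} \td(T_P^{\vir})\, \ch(\sigma')\, D \]
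for a single integral polynomial $\sigma'$ in the $\lambda^j[\zeta_k]$.

The right side is deformation invariant. We may therefore replace $X_0$ by $X$, and the $\zeta_k$ by algebraic classes on $X$ with the same Chern characters. This gives
\[ \phi(D) = \int_{\rr(\CG)} D, \qquad \CG = \CO^{\vir} \otimes \sigma' \in G(P_{n,\beta}(X)). \]
Finally, $P_{n,\beta}(X)$ is a projective scheme. By d\'evissage and resolution of singularities, $\CG$ is an integral combination of pushforwards of structure sheaves of smooth projective varieties $M_j$. Now apply (R1).
\end{proof}

\subsection{Fourier transform}
Let $J$ be the intermediate Jacobian of $X$. Let $v_a$ be a basis of $H^3(X,\BZ) = H_1(J,\BZ)$, let $v^a \in H^1(J,\BZ)$ be the dual basis, and put
\[ u = \sum_a \tau_0(v_a) \otimes v^a \in \BD \otimes H^{\ast}(J,\BQ). \]

\begin{lemma} \label{lemma:fourier}
For every $\phi \in \Lambda(X_0)$ there are algebraic classes $\CE \in K(J)$ and $\CU \in K(J \times X)$ such that, for all $v \in V$,
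\[
\ch(\CE) = \phi(e^{u}), \qquad \pr_{J\ast}\big( \ch(\CU) \cdot v \big) = \phi\Big( e^{u} \sum_{k \geq 0} \tau_k(v) \Big).
\]
\end{lemma}

\begin{proof}
Take $m_j$ and $M_j$ as in Proposition~\ref{prop:algebraic}, and let $\BF_j$ be the family of sheaves on $M_j \times X$. Their support cycles define an Abel--Jacobi map $M_j \to J$. Pull back the Poincar\'e bundle of the principal polarization, or its dual, to $M_j \times J$. This gives a line bundle $\CL_j$ with $c_1(\CL_j) = u$. Define
\[ \CE = \sum_j m_j\, R\pr_{J\ast}(\CL_j), \qquad \CU = \sum_j m_j\, R\pr_{J \times X\ast}(\CL_j \otimes \BF_j). \]
Both formulas follow from Grothendieck--Riemann--Roch.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
By Hironaka there is an iterated blow-up $Y$ of $\p^3$ as in Section~\ref{sec:lines} with a birational morphism $Y \to X_0$. The intermediate Jacobian of $X_0$ is a principally polarized factor of that of $Y$. The decomposition of a principally polarized abelian variety into irreducible factors is unique, and Jacobians of smooth curves are irreducible \cite[Sec.~3]{CG}. So in the notation of \eqref{eq:decomposition},
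\[ H^3(X_0,\BZ) = \bigoplus_{i \in I} H_i \]
for a set $I$ of indices with $C_i$ a curve of positive genus. We transport this decomposition and the projectors $e_i$ to $H^3(X,\BZ)$. We do not yet know that they respect the Hodge structure of $X$.

\vspace{4pt}
\noindent\textbf{Step 1: Transporting the exceptional lines.}
For $i \in I$ let $\phi_i = \langle 1,1 \rangle^Y_{1,\ell_i}$, with $T$ a point. The virtual dimension is $1$. So by \eqref{eq:absolute}, $\phi_i$ vanishes outside the degrees $0$ and $2$ of $\BD$, and
\[ \phi_i\big( \tau_0(v)\tau_0(v') \big) = A_i(v,v'). \]
Define an endomorphism $a_i$ of the unimodular lattice $H^3(X,\BZ)$ by $A_i(v,v') = -(a_i v,v')$. Let $p_i$ be the sum of the $e_j$ over $j \in I$ with $j \leq i$. Proposition~\ref{prop:lines} says that
\begin{equation} \label{eq:triangular}
p_i\, a_i\, p_i = e_i.
\end{equation}

By Theorem~\ref{thm:birational} we have $\phi_i \in \Lambda(X_0)$. Lemma~\ref{lemma:fourier} provides algebraic classes $\CE_i \in K(J)$ and $\CU_i \in K(J \times X)$. Since $\phi_i$ vanishes in degrees above $2$, they have the following properties, with signs independent of $i$:
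\begin{itemize}
\item $\ch_k(\CE_i) = 0$ for $k \geq 2$, and $c_1(\CE_i)$ is the alternating form $\pm A_i$ on $H_1(J,\BZ)$.
\item The component of $\ch_2(\CU_i)$ in $H^1(J) \otimes H^3(X)$ is the map $\pm a_i : H_1(J,\BZ) \to H^3(X,\BZ)$.
\end{itemize}

\vspace{4pt}
\noindent\textbf{Step 2: The projectors.}
Since $A_i$ is a divisor class on $J$, the map $a_i$ is an endomorphism of $J$. If $i$ is the largest element of $I$, then $p_i$ is the identity. Whenever $p_i$ is an endomorphism of $J$, so is $e_i$ by \eqref{eq:triangular}, and hence so is $p_i - e_i$. By descending induction all $e_i$ are endomorphisms of $J$.

\vspace{4pt}
\noindent\textbf{Step 3: Proof of (i).}
By \eqref{eq:triangular}, the sum of the forms $e_i^{\ast}A_i$ is minus the intersection form. So for one choice of sign the algebraic class $\CE = \pm \sum_{i \in I} e_i^{\ast}\CE_i$ satisfies
\[ \ch(\CE) = \mathrm{rk}(\CE) + \theta. \]
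Its total Chern class is then $\exp(\theta)$. As $H^{\ast}(J,\BZ)$ is torsion free, $\theta^k/k! = c_k(\CE)$ holds integrally. Chern classes of algebraic $K$-theory classes lift to the integral Chow ring. This proves (i).

\vspace{4pt}
\noindent\textbf{Step 4: Proof of (ii).}
Since $H^1(X,\BZ) = 0$, the class $c_1(\CU_i)^2$ has no component in $H^1(J) \otimes H^3(X)$. So the cycle $c_2(\CU_i) \in \mathrm{CH}^2(J \times X)$ induces $\pm a_i$. The sum of the cycles $(e_i \times \mathrm{id})^{\ast}c_2(\CU_i)$ then induces
\[ b = \pm \sum_{i \in I} a_i e_i. \]
By \eqref{eq:triangular}, $a_i e_i - e_i$ maps $H_i$ into $\bigoplus_{j > i} H_j$ and is zero on the other summands. Hence $b$ is unipotent up to sign, and is an automorphism of $J$. Pull the cycle back along $b^{-1} \times \mathrm{id}$, and subtract the constant family given by its restriction to $0 \times X$. The Abel--Jacobi map of the result fixes $0$ and is the identity on $H_1(J,\BZ)$. So it is the identity, which proves (ii).

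\vspace{4pt}
\noindent\textbf{Step 5: Proof of (iii).}
By Voisin \cite[Thm.~4.1]{V3}, a rationally connected threefold has a cohomological decomposition of the diagonal if and only if $H^3(X,\BZ)$ is torsion free, there is a universal cycle, and the minimal class of $J$ is algebraic. We have verified all three conditions. \qed

\subsection{Proof of the corollaries}
Corollary~\ref{cor:all} is the contrapositive of Theorem~\ref{thm:main}(iii).

For Corollary~\ref{cor:nodal}, suppose that some smooth fiber is rational. The smooth fibers lie over a connected open subset of $B$, so all of them have a cohomological decomposition of the diagonal. Let $\widetilde{X}$ be the resolution of the nodal fiber. By Voisin's specialization theorem \cite[Thm.~2.1]{V2}, such a decomposition passes to the resolution of a nodal fiber whenever the even integral cohomology of the resolution is algebraic. This holds for $\widetilde{X}$ by \cite{V1}. So $H^3(\widetilde{X},\BZ)$ is torsion free by \cite[Thm.~4.1]{V3}, contrary to the assumption. \qed

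\end{document}
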